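\documentclass[leqno,12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}[Theorem]
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\KK}{{\mathbb{K}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\calA}{{\mathcal{A}}}
\newcommand{\calB}{{\mathcal{B}}}
\newcommand{\calC}{{\mathcal{C}}}
\newcommand{\calT}{{\mathcal{T}}}
\newcommand{\calY}{{\mathcal{Y}}}
\newcommand{\calZ}{{\mathcal{Z}}}
\newcommand{\hh}{\widehat{h}}
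\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\zero}{\operatorname{div}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Small points and finite orbits]{Small points and finite orbits
of doubly elliptic surfaces in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a uniform Bogomolov theorem for the canonical height of Wehler's
K3 surfaces of degree $(2,2,2)$ over function fields, with constants that
depend neither on the surface nor on the characteristic. In characteristic
$p$, we also determine when the finite orbits are Zariski dense, for Wehler
varieties of any dimension and for groups of surface automorphisms that
contain twists along two genus one fibrations.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f_1,\dots,f_r$ be endomorphisms of a projective variety $X$, and let
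$L$ be an ample line bundle with $\sum_l f_l^*L\simeq dL$ for some $d>r$.
Kawaguchi \cite{Ka} attached to such a system a canonical height $\hh$, for
points and for subvarieties. His construction extends those of
Call--Silverman \cite{CS}, Silverman \cite{Si} and Zhang \cite{Zh}. This
paper studies when $\hh$ has a Zariski dense set of small points, and when
the finite orbits are Zariski dense, over fields of any characteristic.

We begin with small points. Kawaguchi asked whether a generic sequence of
small points, if there is one, equidistributes \cite[Question~3.4.1]{Ka}.
Equidistribution is now a theorem of Yuan \cite{Yu1} over number fields, and
of Faber \cite{Fa} and Gubler \cite{Gu} over function fields. For $r\ge2$
it remains to decide whether such a sequence exists and, if it does not,
how small $\hh$ can be.

The basic example with a large group is a \emph{Wehler surface}. By this we
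mean a smooth surface $X\subset(\PP^1)^3$ of degree $(2,2,2)$ whose three
projections to $(\PP^1)^2$ are finite and separable. The covering
involutions $\sigma_1,\sigma_2,\sigma_3$ form a system with $d=5$. Let $K$
be the function field of a curve over an algebraically closed field $k$.
For $X$ over $\Kb$, let $m(X)$ be the infimum of the height of an equation
of $X$, taken over all coordinates on the three factors. It vanishes exactly
when $X$ is defined over $k$ in suitable coordinates
(Lemma~\ref{lem:m}). Our first result answers both questions for these
surfaces.

\begin{Main}[cf.\ \S\ref{subsec:uniform}]\label{thm:A}
There are absolute constants $c>0$ and $N$ with the following property. Let
$K$ be as above, of any characteristic, and let $X$ be a Wehler surface over
$\Kb$ with $m(X)>0$. Then
\begin{enumerate}
\item[(1)] at most $N$ points $x\in X(\Kb)$ satisfy $\hh(x)\le c\,m(X)$;
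\item[(2)] every subvariety $Y\subseteq X$ of positive dimension satisfies
$\hh(Y)\ge \frac c3\,m(X)$.
\end{enumerate}
\end{Main}

Thus a generic sequence of small points exists only when $X$ is constant.
Theorem~\ref{thm:A} is an analogue for K3 surfaces of the uniform Bogomolov
theorem for curves over function fields, due to Looper--Silverman--Wilms
\cite{LSW} and Yuan \cite{Yu2}.

We turn to finite orbits. Cantat and Dujardin \cite{CD} considered groups of
surface automorphisms, defined over a number field, that contain parabolic
and loxodromic elements. They proved that the finite orbits are Zariski dense
only for Kummer groups. Over $\CC$ they obtained finiteness when there is no
invariant curve and the surface is not a torus. Related results are due to
Corvaja--Tsimerman--Zannier \cite{CTZ} and, in higher dimension, to
Dolce--Tropeano--Amerik \cite{DTA}. All of this is in characteristic zero.
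The proof in \cite{CD} uses the ergodic theory of complex surfaces, and
\cite{CTZ} uses the Betti map. Neither tool exists in characteristic $p$.
The statement must also change, because every orbit over $\Fb$ is finite.

We call an irreducible hypersurface of degree $(2,\dots,2)$ in
$(\PP^1)^{n+1}$, $n\ge2$, a \emph{Wehler variety} if fixing any $n-2$
coordinates at general values gives a Wehler surface. A general hypersurface
of this degree is one. It is a Calabi--Yau variety with $n+1$ birational
involutions, cf.\ \cite{CO}.

\begin{Main}[cf.\ \S\ref{subsec:orbits}]\label{thm:B}
Let $\KK$ be an algebraically closed field.
\begin{enumerate}
\item[(1)] If a Wehler surface over $\KK$ has more than $N$ points with finite
orbit, then in suitable coordinates it is defined over the algebraic closure
of the prime field.
\item[(2)] Assume that $\KK$ has characteristic $p>0$. A Wehler variety of any
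dimension has a Zariski dense set of finite orbits if and only if, in
suitable coordinates, it is defined over a finite field.
\end{enumerate}
\end{Main}

Our last result concerns arbitrary surfaces. Let $\pi:X\to B$ be a fibration
of a smooth projective surface over $\KK$ whose generic fiber is smooth of
genus one. A \emph{twist along $\pi$} is an automorphism $g$ with
$\pi\circ g=\pi$ that acts on the generic fiber as the translation by a point
of its Jacobian of positive N\'eron--Tate height over $\KK(B)/\KK$. Twists are
parabolic automorphisms.

\begin{Main}[cf.\ \S\ref{sec:twists}]\label{thm:C}
Let $X$ be a smooth projective surface over an algebraically closed field of
characteristic $p>0$. Let $\Gamma\subseteq\Aut(X)$ be a finitely generated
group that contains a twist along a fibration $\pi$ and does not preserve
$\pi$. Then the finite orbits of $\Gamma$ are Zariski dense if and only if
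there is a dominant rational map from $X$ to a projective surface $X'$,
equivariant for a birational action of $\Gamma$ on $X'$, such that one of the
following holds.
\begin{enumerate}
\item[(a)] $X'$ and the action are defined over a finite field.
\item[(b)] There is a dominant rational map $A\dashrightarrow X'$ from an
abelian surface, and each $\gamma\in\Gamma$ lifts to an automorphism of the
variety $A$ that sends $0$ to a torsion point.
\end{enumerate}
\end{Main}

The results have three limits. Groups without a twist are not treated. The
constants $c$ and $N$ are ineffective. We prove nothing about surfaces defined
over number fields.

The proofs are algebraic. A twist gives a height on the base of its
fibration, which was studied by Tate \cite{Ta} and DeMarco--Mavraki \cite{DM}.
We show that if a subvariety of a product of such curves has dense points of
height zero, then so do its fibers over points of height zero. Cutting down
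small subvarieties is an old idea, see \cite{XY} and the references there.
For the use of the Hodge index theorem in dynamics, see \cite{YZ},
\cite{Ca} and \cite{GNY}. We then apply this property to the slopes of a family
of correspondences through a point. That device comes from work on Zilber's
trichotomy for reducts of fields \cite{Ra}, \cite{HS}. Uniformity is obtained
by working in a limit of function fields, which is a globally valued field in
the sense of \cite{BDHS}.

In \S1 we introduce the limit field and its heights. In \S2 we prove the
result on fibers. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in \S3, and
Theorem~\ref{thm:C} in \S4.

\section{Heights along a sequence of function fields}

\subsection{Quick review of heights over function fields}
A general reference for this subsection is \cite{La}. Let $K=k(\calC)$, where
$\calC$ is a smooth projective curve over an algebraically closed field $k$.
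For a finite extension $K'=k(\calC')$ and $a\in\PP^n(K')$, put
\[
h(a)=\frac1{[K':K]}\sum_{v\in\calC'}\max_l(-\ord_v a_l).
\]
Then $h(a)=0$ if and only if $a\in\PP^n(k)$. The height of a form is that of
its coefficients, and the height of a linear subspace is that of its
Pl\"ucker coordinates. A subspace and its annihilator have the same height.
It is at most the sum of the heights of the members of any basis of either.

A \emph{model} of a projective variety $Y$ over $\Kb$ is a projective variety
$\calY\to\calC'$ with geometric generic fiber $Y$. We enlarge $K'$ whenever
this is convenient, and we divide all intersection numbers on $\calY$ by
$[K':K]$. A morphism $u:Y\to\PP^n$ extends to a morphism $\calY\to\PP^n_k$ on
a suitable model. The class $H_u=u^*\OO(1)$ is nef, and
$H_u\cdot\overline y=h(u(y))$, where $\overline y$ is the section defined by a
point $y$. We write $\deg_Y$ for the degree on the generic fiber.

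Suppose that $\calY$ is normal and that $u$ is given by a tuple of rational
functions $(u_0,\dots,u_n)$. Then $H_u$ is the class of the Cartier divisor
\[
D(u_0,\dots,u_n)=\max_l(-\zero u_l).
\]

\subsection{The limit field}\label{subsec:limit}
Let $K_i$, $i\ge1$, be function fields as above. Their constant fields $k_i$
and their characteristics may vary. Let $t_i>0$ be real numbers. Fix a
non-principal ultrafilter on the positive integers. The symbol $\lim_i$ and
the words ``almost all $i$'' refer to it. For a point $a=(a_i)$ of projective
space over the ultraproduct of the $\Kb_i$, put
\[
h(a)=\lim_i h(a_i)/t_i\in[0,\infty].
\]
Let $F$ be the set of elements $a$ of the ultraproduct with $h(a:1)<\infty$,
and let $F_0$ be the set of those with $h(a:1)=0$. By Gauss's lemma both are
algebraically closed fields.

A finite collection of varieties and morphisms over $F$ involves finitely many
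coefficients. It therefore has a counterpart over $\Kb_i$ for almost all $i$,
which we mark with the index $i$ when necessary. Constructible properties,
such as irreducibility, smoothness and degrees, pass in both directions.
Intersection numbers over $F$ are defined in the same way as heights, by
dividing by $t_i$ and taking $\lim_i$.

The error terms in Weil's height machine are bounded by the heights of the
coefficients of finitely many polynomial identities. For data over $F$ these
identities can be chosen over $F$. Hence the error terms over $\Kb_i$ are at
most $Ct_i$ for almost all $i$. For example, let $u,w$ be morphisms from a
smooth projective curve $B$ over $F$ to projective spaces, and let
$r\deg u>\deg w$. Then there is a constant $C$ such that for almost all $i$,
\begin{equation}\label{eq:weil}
h(w_i(b))\le r\,h(u_i(b))+Ct_i\qquad\text{for all }b\in B_i(\Kb_i).
\end{equation}

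\subsection{Heights of subvarieties}
The next lemma consists of the two halves of Zhang's inequality \cite{Zh}. We
include a proof because we need the second half over $F$.

\begin{Lemma}\label{lem:zhang}
Let $Y$ be a projective variety of dimension $e$. Let $u:Y\to\PP^n$ be a
morphism that is generically finite onto its image, and put
$\delta=\deg_YH_u$.
\begin{enumerate}
\item[(1)] Suppose the ground field is $\Kb$. Outside any proper closed subset
of $Y$ there is a point $y$ with $h(u(y))\le H_u^{e+1}/\delta$.
\item[(2)] Suppose the ground field is $F$. If the points with
$h(u(y))\le\varepsilon$ are Zariski dense, then
$H_u^{e+1}\le(e+1)\delta\varepsilon$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Pull back $e$ general hyperplanes defined over $k$. They meet properly on
$\calY$. Since $k$-points are Zariski dense in the space of hyperplanes over
$\Kb$, they cut $Y$ in $\delta$ points, counted with multiplicity, outside
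the given subset. As $H_u$ is nef, the heights of these points add up to at
most $H_u^{e+1}$.

(2) Choose $e+2$ linear forms over $k_i$ with no common zero on $\calY_i$.
Composing $u$ with them does not change $H_u$, so we may assume $n=e+1$. Let
$G$ be an irreducible equation of $u(Y)$, of degree $\delta'$. The closure of
$\{G_i=0\}$ in $\PP^{e+1}\times\calC'$ has height $h(G_i)$, so that
$H_u^{e+1}=(\delta/\delta')h(G)$.

Let $S_q$ be the space of forms of degree $q$, and let $s_q=\dim S_q$. By
Gauss's lemma, $G\cdot S_{q-\delta'}\subset S_q$ has height
$s_{q-\delta'}h(G)$. Its annihilator is spanned by the evaluations at
$s_q-s_{q-\delta'}$ points of height at most $\varepsilon$. Therefore
\[
s_{q-\delta'}\,h(G)\le(s_q-s_{q-\delta'})\,q\,\varepsilon .
\]
Letting $q\to\infty$ gives $h(G)\le(e+1)\delta'\varepsilon$.
\end{proof}

\section{Small subvarieties of products of curves}

We keep the notation of \S\ref{subsec:limit}. The letter $C$ denotes constants
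that do not depend on the indices $i,j,m$.

\subsection{Tate heights}\label{subsec:tate}
A \emph{marked curve} over $F$ consists of a smooth projective curve $B$, an
affine open subset $B^\circ\neq\emptyset$, an elliptic curve $J\to B^\circ$
given by a Weierstrass equation, and a section $P$ of positive N\'eron--Tate
height over $F(B)/F$. Let $a_j:B\to\PP^1$ be the first Weierstrass coordinate
of $2^jP$. The condition on $P$ says that $4^{-j}\deg a_j$ has a positive
limit.

Choose a tuple $w$ of regular functions on $B^\circ$ that defines a closed
embedding of $B$. We require it to contain $1$, the Weierstrass coefficients
and the inverse of the discriminant. Duplication acts on the first coordinate
through a pair $\Psi$ of binary quartic forms whose resultant is, up to sign,
the square of the discriminant. On normal models of $B_i$ put
\[
W=D(w),\qquad N_j=4^{-j}D\bigl(\Psi^j(a_0,1)\bigr).
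\]
The divisor $W$ is effective and its support contains no section
$\overline b$ with $b\in B_i^\circ$. The class of $N_j$ is $4^{-j}H_{a_j}$.
The ultrametric inequality and the resultant identities bound
$4^{j+1}(N_{j+1}-N_j)$ on both sides by fixed multiples of $W$. Summing, we get
\begin{equation}\label{eq:cauchy}
-C4^{-m}W\le N_j-N_m\le C4^{-m}W\qquad(j\ge m).
\end{equation}

For $b\in B_i^\circ(\Kb_i)$ put $\eta_j(b)=4^{-j}h(a_j(b))$. We intersect
\eqref{eq:cauchy} with $\overline b$. This shows that
$\eta(b)=\eta_\infty(b)=\lim_j\eta_j(b)$ exists and that
\begin{equation}\label{eq:point}
|\eta_j(b)-\eta_m(b)|\le C4^{-m}h(w(b))\qquad(m\le j\le\infty).
\end{equation}
The number $\eta(b)$ is twice the N\'eron--Tate height of $P_b$. Fix $j_0$
with $\deg a_{j_0}>2C\deg w$, where $C$ is the constant in \eqref{eq:point}.
By \eqref{eq:weil} and \eqref{eq:point}, for almost all $i$ and with a new
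constant,
\begin{equation}\label{eq:bounded}
h(w(b))\le C\,(\eta_j(b)+t_i)\qquad(j_0\le j\le\infty).
\end{equation}

For $b=(b_i)\in B^\circ(F)$ we define the \emph{Tate height} by
$\eta(b)=\lim_i\eta(b_i)/t_i$. By \eqref{eq:point} it equals
$\lim_j4^{-j}h(a_j(b))$.

\begin{Definition}
Let $B_1,\dots,B_r$ be marked curves. A point of $\prod B_l(F)$ is \emph{null}
if each of its coordinates lies in $B_l^\circ$ and has Tate height zero. An
irreducible closed subvariety of $\prod B_l$ is \emph{small} if its null
points are Zariski dense.
\end{Definition}

By \eqref{eq:bounded}, null points have bounded Weil height.

\subsection{Fibers of small subvarieties}

\begin{Proposition}\label{prop:fiber}
Let $Y\subseteq\prod B_l$ be small and let $b\in B_1(F)$ be null. Let $Z$ be an
irreducible component of $Y\cap\pr_1^{-1}(b)$ that meets $\prod B_l^\circ$.
Then $Z$ is small.
\end{Proposition}

\begin{proof}
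We may assume that $Y$ dominates $B=B_1$. Let $e=\dim Y$, so that
$\dim Z=e-1$. Let $M_j$ be the sum of the pull-backs of the divisors $N_j$ of
all the factors. Then $4^jM_j$ is of the form $H_u$, and $u$ is finite for
large $j$. The degrees $\deg_YM_j$, $\deg_ZM_j$ and $\deg_BN_j$ have positive
limits. By \eqref{eq:point} and \eqref{eq:bounded}, null points have
$M_j$-height at most $C4^{-j}$. Lemma~\ref{lem:zhang}(2) then gives
\begin{equation}\label{eq:Ysmall}
M_j^{e+1}\cdot\calY_i\le C4^{-j}t_i
\end{equation}
for each large $j$ and almost all $i$.

\begin{Claim}
For each $m$ there is a constant $C_m$ with the following property. For each
$j\ge m$ and almost all $i$, there are a smooth model $\calB$ of $B$ over $\Kb_i$, on
which $a_j$ is a morphism, and a $\QQ$-divisor $b^*\ge\overline b$ on $\calB$,
such that
\[
N_j\cdot b^*\le C4^{-m}t_i,\qquad -(b^*)^2\le C_mt_i .
\]
\end{Claim}

Let $\iota:B\to\PP^n$ be the closed embedding given by $(a_m,w)$ and the Segre
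map. Let $\calB_m$ be the normalization of the closure of its image in
$\PP^n\times\calC'$. Choose a smooth model $\calB\to\calB_m$ on which $a_j$ is
a morphism and on which the ideal of the section $\overline{\iota(b)}$ pulls
back to an invertible ideal $\OO(-b')$. Let $b^*$ be Mumford's pull-back of
$\overline b$ from $\calB_m$. Thus $b^*-\overline b$ is effective and
exceptional over $\calB_m$, and $b^*$ is orthogonal to every exceptional curve.

It follows that $b^*\cdot E\ge0$ for every prime divisor $E\ne\overline b$. By
\eqref{eq:cauchy}, the divisor $N_m+C4^{-m}W-N_j$ is effective and does not
contain $\overline b$. Since $N_m$ and $W$ are pulled back from $\calB_m$,
\[
N_j\cdot b^*\le\eta_m(b_i)+C4^{-m}h(w(b_i))
\le\eta(b_i)+2C4^{-m}h(w(b_i)).
\]
This gives the first inequality, because $b$ is null.

Let $\Phi$ be the class of a fiber of $\calB\to\calC'$, scaled so that
$\Phi\cdot\overline b=1$. Put $A=H_\iota+h(\iota(b_i))\Phi$. The section
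$\overline{\iota(b)}$ is cut out by $2\times2$ minors, so $A-b'$ is nef. Hence
\[
0\le(A-b')^2\le A^2+b'^2 .
\]
The divisor $b'-b^*$ is exceptional, so $(b^*)^2\ge b'^2\ge-A^2$. Finally, $B$
has infinitely many null points, so $H_\iota^2=O(t_i)$ by
Lemma~\ref{lem:zhang}(2). Thus $A^2\le C_mt_i$, and the claim is proved.

\smallskip
Let $\calY$ be a model of $Y_i$ that carries $M_j$ and has a morphism
$p:\calY\to\calB$ extending $\pr_1$. Put
\[
\beta=\frac{p_*(M_j^e)}{\deg_YM_j},\qquad \nu=\frac{N_j}{\deg_BN_j}.
\]
These are nef classes on the surface $\calB$ with
$\beta\cdot\Phi=\nu\cdot\Phi=1$. Since $M_j-p^*N_j$ is nef,
\eqref{eq:Ysmall} gives $\beta\cdot\nu\le C4^{-j}t_i$. The classes
$\xi=\beta-\nu$ and $\kappa=b^*-\nu$ are orthogonal to $\Phi$, and
\[
-\xi^2\le2\beta\cdot\nu,\qquad -\kappa^2\le-(b^*)^2+2\nu\cdot b^* .
\]
By the Hodge index theorem, $(\xi\cdot\kappa)^2\le\xi^2\kappa^2$. Therefore
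\[
\beta\cdot b^*=\xi\cdot\kappa+\nu\cdot b^*+\beta\cdot\nu-\nu^2
\le\bigl(C'_m2^{-j}+C4^{-m}\bigr)t_i ,
\]
where $C'_m$ depends only on $m$. The closure $\calZ$ of $Z_i$ is a component
of the effective Cartier divisor $p^*\overline b\le p^*b^*$. Hence
$M_j^e\cdot\calZ\le(\deg_YM_j)\,\beta\cdot b^*$. We let $j$ and then $m$ tend
to infinity, and obtain
\[
\lim_{j\to\infty}\ \lim_i\ \frac{M_j^e\cdot\calZ_i}{t_i}=0 .
\]

Now let $Z'\subsetneq Z$ be a closed subset that contains
$Z\setminus\prod B_l^\circ$. Let $\varepsilon_i$ be the infimum of the sum of
the Tate heights of the coordinates on $(Z_i\setminus Z'_i)(\Kb_i)$. By
Lemma~\ref{lem:zhang}(1), \eqref{eq:point} and \eqref{eq:bounded}, we have
$\lim_i\varepsilon_i/t_i=0$. Choose points at which the sum is at most
$\varepsilon_i+t_i/i$. By \eqref{eq:bounded} they define a point of
$(Z\setminus Z')(F)$, and this point is null.
\end{proof}

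\begin{Corollary}\label{cor:isolated}
Let $Y\subseteq\prod B_l$ be small, let $y\in Y(F)\cap\prod B_l^\circ$, and let
$I$ be a set of indices. Suppose that $y_l$ is null for $l\in I$, and that $y$
is isolated in its fiber of $Y\to\prod_{l\in I}B_l$. Then $y$ is null.
\end{Corollary}

\begin{proof}
Fix the coordinates in $I$ one at a time, and each time keep a component
through $y$. By Proposition~\ref{prop:fiber} all these components are small.
The last one is $\{y\}$.
\end{proof}

\section{Wehler surfaces}

\subsection{Quick review of Wehler surfaces}
Let $X=\{G(x,y,z)=0\}$ be a Wehler surface over an algebraically closed field.
It is a K3 surface. Let $\pi_1,\pi_2,\pi_3$ be the coordinates $x,y,z$, and put
$L_l=\pi_l^*\OO(1)$ and $L=L_1+L_2+L_3$. Then $L_l^2=0$, and
$L_l\cdot L_{l'}=2$ for $l\ne l'$. The involution $\sigma_1$ fixes $y$ and $z$,
and $\sigma_1^*L_1=-L_1+2L_2+2L_3$. The other two involutions behave
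symmetrically, so $\sum_l\sigma_l^*L=5L$. Let $\Gamma$ be the group they
generate. The rational function
\[
R=\frac{dx\wedge dz}{dx\wedge dy}
\]
is the slope $dz/dy$ of the fibers of $\pi_1$.

\begin{Lemma}\label{lem:wehler}
\begin{enumerate}
\item[(1)] All fibers of $\pi_1$ are reduced, the generic fiber is smooth, and
$g=\sigma_2\sigma_3$ is a twist along $\pi_1$. The same holds after permuting
the indices.
\item[(2)] No curve is $\Gamma$-invariant. For each $n$, only finitely many
points have an orbit with at most $n$ elements.
\item[(3)] $R$ vanishes on an irreducible curve along which neither $y$ nor $z$
is constant.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The projections are finite, so a fiber is a $(2,2)$-curve that contains no
line of a ruling. It is therefore integral, or a sum of two smooth
$(1,1)$-curves. These two curves are distinct, because a smooth rational curve
on $X$ has self-intersection $-2$.

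The formulas above give $g^{n*}L_2=4n^2L_1+O(n)$, so $g$ has infinite order.
Suppose the geometric generic fiber were singular. Then the characteristic
would be $2$ or $3$ and the fiber would be a cuspidal rational curve
\cite{BM}. The two involutions would act on its smooth locus by affine maps
with linear part $\pm1$, and $g$ would have finite order. So the generic fiber
is smooth. Each involution has the form $Q\mapsto Q_0-Q$ on it, so $g$ is the
translation by a point $P$. For a multisection $S$, the number
$L_2\cdot g^n(S)$ is a Weil height of $S+nP$, and it grows like $n^2$. Hence
$P$ has positive N\'eron--Tate height.

(2) An invariant curve $Z$ would satisfy $5L\cdot Z=3L\cdot Z$. The points
whose orbit has at most $n$ elements form a proper closed invariant subset,
which must then be finite.

(3) Let $R_2$ and $R_3$ be the ramification divisors of $(\pi_1,\pi_3)$ and
$(\pi_1,\pi_2)$. Then
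\[
\zero R=R_2-R_3+2\pi_2^*(\infty)-2\pi_3^*(\infty).
\]
A point of $R_2\cap R_3$ is a critical point of $\pi_1$. By (1), $R_2$ and
$R_3$ therefore have no common component. By the description of the fibers,
every component of a fiber of $\pi_2$ or $\pi_3$ is orthogonal to
$L_1-L_2-L_3$. But $R_2\sim2L_1+2L_3$ has intersection number $-8$ with this
class. So some component of $R_2$ lies in no such fiber.
\end{proof}

Now let the ground field be $\Kb$, and put $h_L=h(x)+h(y)+h(z)$. Write
$G=G_0+G_1z+G_2z^2$. The forms $G_0,G_1,G_2$ in $x,y$ have no common zero. By
Gauss's lemma,
\[
h(z)+h(z\circ\sigma_3)=h(G_0:G_1:G_2)=2h(x)+2h(y)+O(1).
\]
Hence $|\sum_lh_L\circ\sigma_l-5h_L|\le C_X$ for some constant $C_X$. The
construction of \cite[\S1.2]{Ka} applies without change, and gives
\[
\hh=\lim_{n\to\infty}5^{-n}\sum_{l_1,\dots,l_n}
h_L\circ\sigma_{l_1}\circ\cdots\circ\sigma_{l_n}.
\]
This function does not depend on the coordinates, and it satisfies
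\begin{equation}\label{eq:canonical}
\hh\ge0,\qquad\sum_l\hh\circ\sigma_l=5\hh,\qquad|\hh-h_L|\le C_X/2 .
\end{equation}
It vanishes on finite orbits. The $n$-th term of the limit is the height
attached to a nef class $L^{(n)}$, which is $5^{-n}H_u$ for some morphism $u$.
As in \cite[\S2.3]{Ka}, the canonical height of a subvariety $Y$ of dimension
$e$ is
\[
\hh(Y)=\lim_{n\to\infty}\frac{(L^{(n)})^{e+1}\cdot\calY}{(e+1)\deg_YL}.
\]

\begin{Lemma}\label{lem:m}
We have $m(X)=0$ if and only if $X$ is defined over $k$ in suitable
coordinates.
\end{Lemma}

\begin{proof}
One direction is clear. Let $\Omega\subset\PP^{26}$ be the orbit of $G$ under
$\mathrm{PGL}_2^3$, and let $I_q$ be the space of forms of degree $q$ that
vanish on $\Omega$. For any $G'\in\Omega$, the space $I_q$ is the kernel of a
matrix whose entries are forms of degree $q$, over the prime field, in the
coefficients of $G'$. Hence $h(I_q)\le C_q\,h(G')$, with $C_q$ independent of
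$G'$. If $m(X)=0$, then every $I_q$ is defined over $k$. So the $k$-points are
dense in the closure of $\Omega$, and one of them lies in the open subset
$\Omega$.
\end{proof}

\subsection{Small Wehler surfaces are constant}
Let $X$ be a Wehler surface over the limit field $F$. By
Lemma~\ref{lem:wehler}(1), the $l$-th factor $\PP^1$ becomes a marked curve
$B_l$. We take $B_l^\circ\subset\mathbb A^1$ small enough that $\pi_l$ is
smooth over it. Let $\Lambda_l$ be the set of null points of $B_l$.

\begin{Theorem}\label{thm:constant}
If $X\subset B_1\times B_2\times B_3$ is small, then in suitable coordinates
$X$ is defined over $F_0$.
\end{Theorem}

\begin{proof}
The sets $\Lambda_l$ are infinite. The projections of $X$ to $(\PP^1)^2$ are
finite, so Corollary~\ref{cor:isolated} gives:
\begin{itemize}
\item[($*$)] if two coordinates of a point of $X\cap\prod B_l^\circ$ are null,
then so is the third.
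\end{itemize}

We first construct a family of germs with varying slope. Take
$y_0,y_1\in\Lambda_2$. Let $T\subset B_1\times B_1\times B_3$ be a component of
the curve
\[
\{(x,x',z)\mid (x,y_0,z)\in X,\ (x',y_1,z)\in X\},
\]
and consider on $T$ the function
\[
s=R(x,y_0,z)/R(x',y_1,z).
\]
We can arrange that $s$ is not constant. Indeed, choose $y_1$ so that
$\pi_2^{-1}(y_1)$ meets the support of $\zero R$ in a finite set $\Sigma$. Let
$Z$ be the curve of Lemma~\ref{lem:wehler}(3). For all but finitely many $y_0$,
the fiber $\pi_2^{-1}(y_0)$ meets $Z$ at a point that lies on no other
component of $\zero R$ and whose coordinate $z$ is not in $\pi_3(\Sigma)$. On a
component $T$ that passes over this point, $s$ has a zero and is not
identically zero.

Let $T^\circ$ be the set of smooth points of $T$ with coordinates in the
$B_l^\circ$ such that $(\pi_1,\pi_2)$ and $(\pi_1,\pi_3)$ are \'etale at
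$(x,y_0,z)$ and at $(x',y_1,z)$. By ($*$), all points of $T^\circ$ over
$\Lambda_3$ are null. For $t=(x,x',z)\in T^\circ$, the conditions
\[
(x,y,z_1)\in X,\qquad(x',y',z_1)\in X
\]
define algebraic power series $z_1$ and $y'=\gamma_t(y)$ in $u=y-y_0$, with
constant terms $z$ and $y_1$. We have $\gamma_t(y)=y_1+s(t)u+O(u^2)$.

Consider invertible algebraic germs of maps between points of $B_2^\circ$. Call
such a germ \emph{admissible} if the Zariski closure of its graph is small. By
Corollary~\ref{cor:isolated}, a point of this closure in $(B_2^\circ)^2$ is
then null as soon as one of its coordinates is null. Hence inverses and
composites of admissible germs are admissible. By ($*$), $\gamma_t$ is
admissible when $t$ is null.

\begin{Claim}\label{claim:slope}
Let $\rho$ be an admissible germ with $\rho(y_0)=y_1$. If $t\in T^\circ$
satisfies $s(t)=\rho'(y_0)$, then $t$ is null.
\end{Claim}

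Let $\tau$ be a local parameter of $T$ at $t$. We regard
$(x,x',z,y,z_1,y')$ as a tuple in $F[[\tau,u]]$, and let $S$ be its Zariski
closure. This is a surface that dominates $T\times B_2$, and it is small by
($*$). The projection $(y,y'):S\to B_2^2$ is dominant. Otherwise $y'$ would be
algebraic over $F(y)$, and the coefficient $s$ of its expansion in $u$ would be
constant.

Write $y'-\rho(y)=u\,\Xi(\tau,u)$. The series $\Xi(\tau,0)=s-s(t)$ is nonzero
and vanishes at $\tau=0$. So $\{\Xi=0\}$ has a formal branch through the origin
on which $u\ne0$. Let $Y\subset S$ be the Zariski closure of this branch. It
lies over the closure of the graph of $\rho$, so it is a curve, and $y$ is not
constant on it. It contains the point $q=(t,y_0,z(t),y_1)$, whose coordinates
lie in the $B_l^\circ$.

The projection $(y,y')$ contracts only finitely many curves of $S$, and $Y$ is
not one of them. Consider the points of $Y$ with $y\in\Lambda_2$. All but
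finitely many of them have coordinates in the $B_l^\circ$, satisfy
$y'\in\Lambda_2$, and are isolated in their fibers of $S\to B_2^2$. By
Corollary~\ref{cor:isolated} they are null, so $Y$ is small. Since $y_0$ is
null, the same corollary applied to $Y$ shows that $q$ is null. This proves the
claim.

\begin{Claim}\label{claim:phi}
There is a non-constant $\varphi\in F(z)$ that maps all but finitely many
points of $\Lambda_3$ into $F_0$.
\end{Claim}

Let $t_0,t_1\in T^\circ$ be null, and put $\lambda=s(t_1)/s(t_0)$. The germ
$\gamma_{t_0}\circ(\gamma_{t_0}^{-1}\circ\gamma_{t_1})^n$ is admissible, and its
slope is $s(t_0)\lambda^n$. By Claim~\ref{claim:slope}, this slope either lies
in the finite set $F\setminus s(T^\circ)$ or is the value of $s$ at a null
point. So its height is bounded independently of $n$, and $\lambda\in F_0$.
The characteristic polynomial of $s/s(t_0)$ over $F(z)$ has a non-constant
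coefficient. We take this coefficient as $\varphi$, which proves the claim.

\smallskip
To finish, choose $b\in\Lambda_1$ such that the translation
$g=\sigma_2\sigma_3$ of $E=\pi_1^{-1}(b)$ has order greater than
$2\deg\varphi$, possibly infinite. Only finitely many $b$ are excluded. Put
$\Lambda=E\cap\pi_3^{-1}(\Lambda_3)$. By ($*$), it differs from
$E\cap\pi_2^{-1}(\Lambda_2)$ by a finite set.

Let $\calA\subset F(E)$ be the field of functions that map all but finitely
many points of $\Lambda$ into $F_0$. It contains $\varphi(z)$, and it is stable
under $\sigma_2$ and $\sigma_3$. It is linearly disjoint from $F$ over $F_0$,
because a linear relation between its members can be tested by evaluation on
$\Lambda$. So $\calA$ is the function field of a smooth projective curve $E'$
over $F_0$. We obtain a $g$-equivariant morphism $\psi:E\to E'_F$ of degree at
most $2\deg\varphi$. It maps all but finitely many points of $\Lambda$ into
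$E'(F_0)$.

If $E'$ had genus zero, then $g$ would fix a point of $E'_F$. The fiber of
$\psi$ over that point would be a $g$-invariant set with at most
$2\deg\varphi$ elements, which is impossible. So $E'$ has genus one. Choose the
origin of $E$ over a point of $E'(F_0)$. Then $\psi$ is an isogeny, so $E$ and
$\psi$ are defined over the algebraically closed field $F_0$. All but finitely
many points of $\Lambda$ are then $F_0$-rational.

In particular, the maps $y$ and $z$ of degree two on $E$ each have a fiber
defined over $F_0$. After M\"obius transformations, both maps are defined over
$F_0$. In the new coordinates, all but finitely many points of $\Lambda_2$ and
$\Lambda_3$ are $F_0$-rational. The same argument on a fiber of $\pi_2$ gives
such a coordinate for $\Lambda_1$. Thus $X$ has a Zariski dense set of
$F_0$-points, and it is defined over $F_0$.
\end{proof}

\subsection{The uniform lower bound}\label{subsec:uniform}

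\begin{proof}[Proof of Theorem~\ref{thm:A}]
(1) Suppose that no pair $(c,N)$ works. Then for each $i$ there are a function
field $K_i$ and a Wehler surface $X_i$ over $\Kb_i$, with $m(X_i)>0$, that has
more than $i$ points of canonical height at most $m(X_i)/i$. Choose
coordinates in which an equation $G_i$ of $X_i$ satisfies
$h(G_i)\le2m(X_i)$, and put $t_i=h(G_i)$. The $G_i$ define a Wehler surface
$X$ over the limit field $F$.

By \S\ref{subsec:limit} we may take $C_{X_i}=O(t_i)$ in \eqref{eq:canonical}.
So $\hh=\lim_i\hh/t_i$ is defined on $X(F)$ and satisfies
\eqref{eq:canonical} there. The given points yield infinitely many points of
$X(F)$ with $\hh=0$. The set of all such points is $\Gamma$-invariant by
\eqref{eq:canonical}. By Lemma~\ref{lem:wehler}(2) it is Zariski dense.

Let $Q$ be such a point, with $b=\pi_1(Q)\in B_1^\circ$. The points
$g^n(Q)=Q+nP_b$ have bounded height. Hence so do the points $a_j(b)$, and
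$\eta(b)=0$. The same holds for the other two coordinates. Therefore $X$ is
small. By Theorem~\ref{thm:constant}, there are coordinates in which the
equation $G'$ of $X$ has $h(G')=0$. This means $\lim_ih(G'_i)/t_i=0$. But
$h(G'_i)\ge m(X_i)\ge t_i/2$, a contradiction.

(2) Let $e=\dim Y\in\{1,2\}$. Apply Lemma~\ref{lem:zhang}(1) to $L^{(n)}$ on
$Y$, avoiding the finitely many points in (1). The heights attached to
$L^{(n)}$ converge uniformly to $\hh$. Letting $n\to\infty$, we get
$c\,m(X)\le(e+1)\hh(Y)$.
\end{proof}

\subsection{Finite orbits in all dimensions}\label{subsec:orbits}
On a Wehler variety $X\subset(\PP^1)^{n+1}$, the involution $\sigma_l$
exchanges the two points of $X$ on a line in the $l$-th direction. It is
defined unless the line lies in $X$. The \emph{orbit} of a point consists of
all points that can be reached from it by applying involutions where they are
defined.

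\begin{proof}[Proof of Theorem~\ref{thm:B}]
(1) Choose coordinates and an algebraically closed field of definition
$\KK_0$ of minimal transcendence degree. By Lemma~\ref{lem:wehler}(2), all
points with finite orbit are $\KK_0$-rational. If the transcendence degree is
positive, write $\KK_0=\overline{k(t)}$ with $k$ algebraically closed. By
minimality and Lemma~\ref{lem:m}, we have $m(X)>0$. Theorem~\ref{thm:A} then
allows at most $N$ points with finite orbit.

(2) If $X$ is defined over a finite field, then every point of $X(\Fb)$ has a
finite orbit. We prove the converse.

A \emph{slice} through $Q\in X$ is obtained by letting two or three coordinates
of $Q$ vary inside $X$. By Lemma~\ref{lem:wehler}(1), there is a dense open set
$U\subset X$ whose points $Q$ have the following properties. All surface
slices through $Q$ are Wehler surfaces, and all curve slices through $Q$ are
smooth. For $l\ne l'$, the points $(\sigma_l\sigma_{l'})^jQ$ with
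$0\le j\le N+2$ have distinct $l$-th coordinates.

Let $Q\in U$ have a finite orbit, and let $S$ be a surface slice through $Q$.
By (1), $S$ is defined over $\Fb$ in suitable coordinates. By
Lemma~\ref{lem:wehler}(2), the orbit of $Q$ in $S$ is $\Fb$-rational in those
coordinates. So if $l$ is one of the three directions of $S$, the $l$-th
coordinates of this orbit lie in a M\"obius image $\ell$ of $\PP^1(\Fb)$.

Such an image is determined by any three of its points. Hence two surface
slices through $Q$ give the same $\ell$ if they share the direction $l$ and one
more direction. It follows that $\ell=\ell_l(Q)$ does not depend on $S$.
Moreover $\ell_l(\sigma_{l'}Q)=\ell_l(Q)$ whenever $\sigma_{l'}Q\in U$, because
the two points lie in a common slice with directions $l$ and $l'$.

\setcounter{Theorem}{1}\setcounter{Claim}{0}
\begin{Claim}
The orbit of the geometric generic point of $X$ is Zariski dense.
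\end{Claim}

Let $Z$ be a component of the closure of this orbit. The closure contains every
curve slice through a point of the orbit, because $\sigma_l\sigma_{l'}$ has
infinite order on that slice. For fixed $l,l'$, the closure of the union of the
curve slices through the points of $Z\cap U$ is irreducible and contains $Z$.
So it equals $Z$. Suppose $\dim Z<n$. Then there is a minimal set $I$ of
coordinates that are algebraically dependent on $Z$, with $\#I\le n$. Take
$l\in I$ and $l'\notin I$. Along the slices with directions $l,l'$, the $l$-th
coordinate varies while the other coordinates in $I$ stay fixed. This
contradicts the minimality of $I$, and proves the claim.

\smallskip
By the claim, there is a finite set $\Sigma$ of words in the $\sigma_l$ with
the following property. For general $Q$, the variety $X$ is the only
hypersurface of degree $(2,\dots,2)$ through $\Sigma Q$, and all points met in
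applying these words lie in $U$. Choose such a $Q$ with finite orbit, and move
each $\ell_l(Q)$ to $\PP^1(\Fb)$. Then $\Sigma Q$ consists of $\Fb$-points, so
$X$ is defined over $\Fb$.
\end{proof}

\section{Surfaces with twists}\label{sec:twists}

Let $X$, $\Gamma$ and $\pi:X\to B$ be as in Theorem~\ref{thm:C}, over a field
$\KK$. Let $g\in\Gamma$ be a twist along $\pi$, given by a section $P$ of the
Jacobian $J$. Choose $B^\circ$ as in \S\ref{subsec:tate}, with $\pi$ smooth
over it. Let $\calT$ be the set of $b\in B^\circ(\KK)$ for which $P_b$ is
torsion. Each order occurs for only finitely many $b$. If $x$ has a finite
orbit and $\pi(\gamma x)\in B^\circ$, then $\pi(\gamma x)\in\calT$. Fix
$\gamma_0\in\Gamma$ such that $\pi'=\pi\circ\gamma_0$ is not constant on the
smooth fibers of $\pi$.

\subsection{Torsion parameters}

\begin{Proposition}\label{prop:torsion}
Assume that $\KK$ has finite positive transcendence degree over $\Fb$, and that
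the finite orbits are Zariski dense. Let $b\in\calT$, put $E=\pi^{-1}(b)$, and
let $\psi:E\to B$ be the restriction of $\pi'$. Then any two points of
$\psi^{-1}(\calT)$ differ by a torsion point.
\end{Proposition}

\begin{proof}
Let $k\subset\KK$ be an algebraically closed subfield over which $\KK$ has
transcendence degree one. Then $\KK=\Kb$ with $K=k(t)$. We apply \S2 with
$K_i=K$ and $t_i=1$. Thus $\KK\subset F$, and the heights on $F$ extend those
on $\KK$. The points of $\calT$ are null.

Let $V$ be the variety of quadruples $(x_1,x_2,x_3,x_4)$ that lie in one fiber
over $B^\circ$ and satisfy $x_4=x_1+x_2-x_3$. It is isomorphic to
$X\times_{B^\circ}J\times_{B^\circ}J$. The points
$(g^mx,g^nx,x,g^{m+n}x)$, where $x$ has a finite orbit, are dense in $V$.
Indeed, over a general $x$, a proper closed subset of $V$ is contained in a
curve of bounded degree in $J_{\pi(x)}^2$. Such a curve cannot contain the
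square of a large finite group.

Let $Y\subset B^5$ be the closure of the image of $V$ under
$(\pi(x_1),\pi'(x_1),\dots,\pi'(x_4))$. By what we have just seen, $Y$ is
small. Over $B^\circ$ it equals the image of $V$, and there its projection to
the first four factors has finite fibers. Let $\Lambda\subset E(\KK)$ be the
preimage under $\psi$ of the null points. Corollary~\ref{cor:isolated} gives
\[
\Lambda+\Lambda-\Lambda\subseteq\Lambda\cup\psi^{-1}(B\setminus B^\circ).
\]

The set $\Lambda$ is infinite and has bounded height, and
$\psi^{-1}(B\setminus B^\circ)$ is finite. Let $a\in\Lambda-\Lambda$. For each
$n$ we can choose $x\in\Lambda$ such that $x+a,\dots,x+na$ all avoid that
finite set. Then $x+na\in\Lambda$. So the height of $na$ is bounded
independently of $n$, and $a$ has N\'eron--Tate height zero over $\KK/k$.

Now let $a$ be a difference of two points of $\psi^{-1}(\calT)$. It has height
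zero for every choice of $k$. If $j(E)\notin\Fb$, choose $k$ with
$j(E)\notin k$. Then $a$ is torsion by \cite[Chap.~6, Theorem~5.4]{La}. If
$j(E)\in\Fb$, take a model of the Jacobian of $E$ over $\Fb$. Then $a$ is
rational over every such $k$, hence over $\Fb$, and again it is torsion.
\end{proof}

\subsection{Classification}
We use the Manin--Mumford theorem in characteristic $p$ in the following form.
\emph{If $E$ is an elliptic curve with $j(E)\notin\Fb$, then an irreducible
closed subvariety of $E^r$ with dense torsion points is a translate of an
abelian subvariety by a torsion point.} See \cite{PR} and \cite{Sc}. It is also
a special case of \cite[Theorem~1.1]{XY}.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Assume that the finite orbits are dense. All the data are defined over an
algebraically closed subfield of finite transcendence degree. So is the closed
set of points whose orbit has at most $n$ elements, for every $n$. We may
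therefore assume that $\KK$ has finite transcendence degree. If $\KK=\Fb$, then
(a) holds with $X'=X$. Otherwise take $E$ and $\psi$ as in
Proposition~\ref{prop:torsion}. We put the origin of $E$ in
$\psi^{-1}(\calT)$, so that this set consists of torsion points.

Suppose first that $j(E)\in\Fb$. Then $E$ and its torsion points are defined
over $\Fb$. Let $B_0$ be the image of the map $B\to\Sym^{\deg\psi}E$ given by
$b\mapsto\psi^*b$. The points of $\calT$ map to $\Fb$-points, so the curve
$B_0$ is defined over $\Fb$. For a finite set $\Sigma\subset\Gamma$ containing
$1$ and $\gamma_0$, let $X_\Sigma\subset B_0^\Sigma$ be the image of $X$ under
the maps $\pi\circ\gamma$ with $\gamma\in\Sigma$. It is a surface with dense
$\Fb$-points, so it is defined over $\Fb$.

For large $\Sigma$, the subfield $\KK(X_\Sigma)\subseteq\KK(X)$ no longer
grows, and it is $\Gamma$-invariant. So $\Gamma$ acts birationally on
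$X'=X_\Sigma$. The graph of each $\gamma$ has dense $\Fb$-points as well. Since
$\Gamma$ is finitely generated, (a) holds.

Suppose next that $j(E)\notin\Fb$. Define $X'\subset B^\Sigma$ in the same way,
with $B$ in place of $B_0$. Let $A_1\subset E^\Sigma$ be a component of the
preimage of $X'$. It maps onto $X'$ and has dense torsion points. So it is an
abelian surface, with origin at a torsion point of $E^\Sigma$. The translations
that preserve the map $A_1\to X'$ form a finite subgroup scheme. Let $A$ be the
quotient of $A_1$ by it, and let $\theta:A\to X'$ be the induced morphism. No
nontrivial subgroup scheme of $A$ preserves $\theta$.

Let $\gamma\in\Gamma$. Let $A_2\subset A_1\times A_1$ be a component of the
preimage of the graph of $\gamma$ that dominates this graph. It also has dense
torsion points, so it is a torsion translate of an abelian surface. The two
projections give maps $\alpha,\beta:A_2\to A$ with
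$\gamma\circ\theta\circ\alpha=\theta\circ\beta$. Up to translation by torsion
points, they are isogenies.

The morphisms $\theta\circ\alpha$ and $\theta\circ\beta$ define the same
subfield of $\KK(A_2)$. A finite subgroup scheme $H\subset A_2$ preserves
either of them exactly when this subfield lies in $\KK(A_2/H)$. The largest
such $H$ is $\ker\alpha$ for the first morphism and $\ker\beta$ for the second.
So the two kernels agree, and $\beta=\widetilde\gamma\circ\alpha$ for an
automorphism $\widetilde\gamma$ of the variety $A$. It lifts $\gamma$ and
preserves the set of torsion points. This proves (b).

\smallskip
Conversely, assume (a), and let $\theta:X\dashrightarrow X'$ be the given map.
Consider points $x$ at which $\theta$ is defined and flat, which lie on no
curve contracted by $\theta$, and which satisfy $\theta(x)\in X'(\Fb)$. They
are dense in $X$. Fix such an $x$, and a finite field $\mathbb F$ over which
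$\theta(x)$ and the action on $X'$ are defined.

If $\theta$ is defined at $\gamma x$, then by faithful flatness $\gamma$ is
defined at $\theta(x)$, and $\theta(\gamma x)\in X'(\mathbb F)$. So the orbit
of $x$ lies in the union of a finite set and the contracted curves. The
one-dimensional part of its closure is invariant and does not contain $x$.
It is therefore empty, and the orbit is finite.

Finally, assume (b). Lift a finite set of generators of $\Gamma$ to $A$, and
let $\widetilde\Gamma\subset\Aut(X\times A)$ be the group generated by the
pairs $(\gamma,\widetilde\gamma)$. It preserves the closure $Z\subset X\times A$
of the fiber product over the generic point of $X'$. Every torsion point
$a\in A$ has a finite orbit. If the fiber of $Z$ over $a$ is finite, then its
points have finite orbits too. The images of these points are dense in $X$.
\end{proof}

\end{document}
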